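\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[text={6.22in,8.6in},centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

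\title{Hall products of lattices and the weight zero cohomology of $\cA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give short proofs of the theorems of Brown, Chan, Galatius, and Payne that
$\bigoplus_g W_0H^*_c(\cA_g)$ is a Hopf algebra and that
$\dim H^{2g+k}_c(\cA_g)$ grows at least exponentially for $k=0$ and almost all
$k>0$. The product is a sum over sublattices. It is compatible with the
coproduct because the short vectors of an orthogonal sum span a direct sum.
For the growth, we average over horospheres to show that the canonical forms
generate a free associative algebra. The only arithmetic in this step is a
count of primitive vectors in $\ZZ^2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper derives the main results of Brown, Chan, Galatius, and Payne
\cite{BCGP} from the geometry of Euclidean lattices. Write $\cA_g$ for the
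moduli space of principally polarized complex abelian varieties of dimension
$g$, and $\cA=\bigsqcup_{g\ge0}\cA_g$. Coefficients are rational unless
another field is shown.

\subsection{The Hopf algebra and its primitives}
Place the weight zero subspace $W_0H^k_c(\cA_g)$ in bidegree $(g,k-g)$.

\begin{theorem}[{\cite[Theorem 1.1]{BCGP}}]\label{thm:hopf}
The space $W_0H^*_c(\cA)$ is a bigraded Hopf algebra, with
graded-cocommutative coproduct given by pullback along the product maps
$\cA_g\times\cA_h\to\cA_{g+h}$.
\end{theorem}

\noindent The whole proof is in Section~\ref{sec:hall}. It rests on the two
observations \eqref{eq:sum} and \eqref{eq:unique} about short vectors.

By a \emph{letter} we mean a monomial
$\eta=\omega^{2g_1-1}\wedge\cdots\wedge\omega^{2g_p-1}$, where $p\ge1$ and
$3\le g_1<\cdots<g_p$ are odd. Its \emph{genus} is $g_p$. Let
$\Omega^*_c[-1]$ be the $\QQ$-vector space with the letters as a basis, where
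$\eta$ has bidegree $(g_p,\deg\eta+1-g_p)$.

\begin{theorem}[{\cite[Theorem 1.2]{BCGP}}]\label{thm:prim}
The bigraded vector space $\Omega^*_c[-1]\otimes\RR$ embeds in the space of
primitives $\Prim(W_0H^*_c(\cA;\RR))$.
\end{theorem}

\begin{theorem}\label{thm:free}
The induced homomorphism from the tensor algebra
\[
T(\Omega^*_c[-1])\otimes\RR\longrightarrow W_0H^*_c(\cA;\RR)
\]
is injective. In particular, $\omega^5,\omega^9,\omega^{13},\ldots$ generate a
free Lie algebra of primitives.
\end{theorem}

\noindent The case of $\omega^5,\ldots,\omega^{45}$ is
\cite[Theorem 1.3]{BCGP}. The first assertion is the statement of
\cite[Conjecture 1.16]{BCGP}, for the product and the classes constructed
here. Our argument treats all letters alike, so the extra generality costs
nothing. It also shortens the lists of exceptions in the growth theorems of
\cite{BCGP}. Let $\varrho=1.3247\ldots$ be the real root of $x^3=x+1$.

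\begin{corollary}\label{cor:growth}
Fix $k\ge0$ outside $\{1,2,3,4,6,7,8,11,12,16\}$. Then there is $c>0$ with
$\dim W_0H_c^{2g+k}(\cA_g)\ge c\varrho^g$ for all large $g$. Likewise, for
$k\ge-1$ outside $\{1,2,3,6,7,11\}$, there is $c>0$ with
$\dim H^{\binom n2-n-k}(\SL_n(\ZZ))\ge c\varrho^n$ for all large $n$.
\end{corollary}

\subsection{Relation to earlier proofs}
In \cite{BCGP}, Theorem~\ref{thm:hopf} comes from a filtered coproduct on the
Waldhausen construction, which makes the Steinberg homology of the groups
$\GL_n(\ZZ)$ a Hopf algebra. Ash, Miller, and Patzt \cite{AMP} obtained such a
structure more directly from the sharbly resolution, and Pal and Payne
\cite{PP} showed that the two agree. To reach $\cA_g$ from either one, one
identifies Steinberg homology with locally finite homology, compares products,
and uses the acyclicity of the inflation complex \cite{BBCMMW}. We work with
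compactly supported cohomology throughout. No Steinberg module, resolution,
duality theorem, or spectral sequence enters.

The earlier proofs of freeness concern the letters $\omega^{2g-1}$, and pass
through the graph complex. That of \cite{BCGP} uses wheel integrals,
Willwacher's theorem on the Grothendieck--Teichm\"uller Lie algebra
\cite{Wil15}, Brown's theorem on mixed Tate motives \cite{Bro12}, and machine
computation. Brown, Panzer, and Portner \cite{BPP} and Patzt and Willwacher
\cite{PW} have since treated all odd $g$, the latter with a much leaner map
from graphs; see also \cite{Wil26}. In these approaches freeness is imported
from the motivic or Grothendieck--Teichm\"uller Lie algebra. Here it is proved
directly, from Lemma~\ref{lem:horo} and Stokes' theorem.

We use no result of \cite{BCGP}. The facts we quote are listed in
Section~\ref{sec:prelim}. Our method does not recover the Hopf structure on
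the later pages of Quillen's spectral sequence, or the links with graphs and
motives.

\begin{remark}
Several of our ingredients have precedents. For functions, the product
\eqref{eq:hall} is the Hall product of Kapranov, Schiffmann, and Vasserot
\cite{KSV}. Using it in cohomology follows the pattern of \cite{KS}, and
related operations on spaces of lattices occur in \cite{KPT}. The filtration
by short vectors is a crude form of the Stuhler--Grayson filtration
\cite{Gra}. Section~\ref{sec:passage} is a topological version of inflation
\cite{BBCMMW}, and is dual to the quotient by a rank one class in \cite{BCGP}.

Compactly supported canonical classes were announced by R.~Lee and constructed
by Brown \cite{Bro23}, and \cite{BCGP} deduce primitivity from vanishing on
block sums. Section~\ref{sec:forms} builds such classes using only the
geodesic action of Borel and Serre \cite{BS}. We do not need, and do not
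check, that they coincide with Brown's. Invariant forms on Levi subgroups, as
in Section~\ref{sec:cycles}, are central to Franke's work on Eisenstein
cohomology \cite{Fra}. A rank one class $\sigma$ has a comparable role in the
cofreeness theorem of Kupers, Rudenko, and Sierra for number fields
\cite{KRS}. The rank two case of Lemma~\ref{lem:horo} is a form of the
equidistribution of closed horocycles, due to Zagier and Sarnak
\cite{Zag,Sar}.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattices and short vectors}
A \emph{lattice} is a free abelian group $L$ of finite rank with an inner
product on $L_\RR$. Sublattices $M\subset L$ are always saturated, and $L/M$
carries the inner product of $M_\RR^\perp$. Let $P_n$ be the space of inner
products on $\RR^n$, and put $\Gamma_n=\GL_n(\ZZ)$. Then $Y_n=P_n/\Gamma_n$ is
the space of lattices of rank $n$.

Let $L_{\le s}$ be the smallest sublattice containing all vectors of length at
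most $e^s$. Let $\mu_i(L)$ be the least $s$ for which $L_{\le s}$ has rank at
least $i$. Write $\mu_{\min}$ and $\mu_{\max}$ for the first and last of these
numbers, with $\mu_{\min}(0)=\infty$ and $\mu_{\max}(0)=-\infty$. By Mahler's
criterion \cite[Chapter V]{Cas}, the map
$(\mu_1,\ldots,\mu_n)\colon Y_n\to\RR^n$ is proper. Since orthogonal
projection does not increase length, we have
\begin{gather}
(L'\oplus L'')_{\le s}=L'_{\le s}\oplus L''_{\le s},\label{eq:sum}\\
\mu_{\max}(M)\le s<\mu_{\min}(L/M)\quad\Longrightarrow\quad M=L_{\le s}.
\label{eq:unique}
\end{gather}

\subsection{Weight zero cohomology}
Let $A_g$ be the moduli space of tropical abelian varieties. It is the
quotient by $\Gamma_g$ of the set of positive semidefinite forms on $\RR^g$
with rational kernel, topologized by the perfect cone decomposition. Extension
by zero identifies $A_{g-1}$ with a closed subspace of $A_g$ with complement
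$Y_g$ \cite[Lemma 4.9 and Proposition 4.11]{BBCMMW}. The usual description of
weight zero cohomology by boundary complexes gives
\begin{equation}\label{eq:comparison}
W_0H^*_c(\cA_g)\cong H^*_c(A_g);
\end{equation}
see \cite[Theorem 3.1]{BBCMMW}. A block sum of perfect cones is a perfect
cone, so block sum is a proper map $A_g\times A_h\to A_{g+h}$. It is the map
of cone complexes attached to the extension of
$\cA_g\times\cA_h\to\cA_{g+h}$ to the perfect cone compactifications
\cite[Proposition 9]{GHT}. Thus the two pullbacks correspond under
\eqref{eq:comparison}.

\subsection{Invariant forms}\label{sec:invariant}
Let $I_n$ be the algebra of $\GL_n(\RR)$-invariant real forms on
$P_n/\RR_{>0}$. We regard forms on this quotient also as forms on $P_n$. For
odd $g\ge3$, put $\omega^{2g-1}=\tr((Q^{-1}dQ)^{2g-1})$, where $Q\in P_n$.
These forms are closed, lie in $I_n$, and are additive under block sum. It is
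classical that $\omega^{2g-1}=0$ for $g>n$, and that $I_n$ is the exterior
algebra on the $\omega^{2g-1}$ with $g\le n$. (This is the computation of the
$\mathrm O(n)$-invariant real cohomology of $\mathrm{SU}(n)/\mathrm{SO}(n)$;
see \cite{Bor,GHV}.) In particular,
\begin{equation}\label{eq:vanish}
\omega^{2g-1}\text{ restricts to zero on }P_k\times P_{g-k}\subset P_g
\quad\text{for }0<k<g.
\end{equation}

\section{The Hall product and the proof of Theorem~\ref{thm:hopf}}
\label{sec:hall}

\subsection{A Hopf algebra of lattices}
Put $\cH_n=H^*_c(Y_n)$ and $\cH=\bigoplus_{n\ge0}\cH_n$. Orthogonal sum
$Y_m\times Y_n\to Y_{m+n}$ is proper, associative, and commutative. Pullback
therefore gives a graded-cocommutative coproduct $\Delta$ on $\cH$.

Let $Y_{m,n}$ be the space of lattices $L$ of rank $m+n$ with a sublattice $M$
of rank $m$. Consider
\[
Y_m\times Y_n\xleftarrow{\ p\ }Y_{m,n}\xrightarrow{\ q\ }Y_{m+n},\qquad
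p(L,M)=(M,L/M),\quad q(L,M)=L.
\]
As maps of orbifolds, $p$ is a bundle of compact tori and $q$ is a covering.
So $p^*$ and summation over fibers $q_!$ are defined on rational cohomology
with compact supports. Set $x*y=q_!p^*(x\times y)$.

We can check identities with real coefficients. Let $\cE_n$ be the complex of
$\Gamma_n$-invariant forms on $P_n$ with compact support in $Y_n$, which
computes $\cH_n\otimes\RR$. On forms, the product is the locally finite sum
\begin{equation}\label{eq:hall}
(\alpha*\beta)(L)=\sum_{M\subset L}\alpha(M)\wedge\beta(L/M),
\end{equation}
where $\alpha(M)$ and $\beta(L/M)$ denote pullbacks along $L\mapsto M$ and
$L\mapsto L/M$.

\begin{proposition}\label{prop:hopf}
The operations $*$ and $\Delta$ make $\cH$ a bigraded Hopf algebra.
\end{proposition}

\begin{proof}
Either bracketing of a triple product is the sum over flags
$M_1\subset M_2\subset L$. So $*$ is associative, with unit
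$1\in\cH_0=\QQ$.

Rescaling lattices is properly homotopic to the identity. Any two classes can
therefore be represented by forms $\alpha$ and $\beta$ supported where
$\mu_{\max}<0$ and $\mu_{\min}>0$, respectively. By \eqref{eq:unique}, only
$M=L_{\le0}$ can contribute to \eqref{eq:hall}. If $L=L'\oplus L''$, this
sublattice splits by \eqref{eq:sum}. Hence
\[
(\alpha*\beta)(L'\oplus L'')=\sum_{M'\subset L',\ M''\subset L''}
\alpha(M'\oplus M'')\wedge\beta(L'/M'\oplus L''/M'').
\]
The right side is obtained from the restrictions of $\alpha$ and $\beta$ to
block sums by applying $(q\times q)_!(p\times p)^*$. By the K\"unneth formula
it represents $\Delta[\alpha]*\Delta[\beta]$. Thus $\cH$ is a bialgebra. It is
connected, so it has an antipode.
\end{proof}

\subsection{From lattices to abelian varieties}\label{sec:passage}
Consider the long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H_c^{k-1}(A_{g-1})\xrightarrow{\ \delta\ }H^k_c(Y_g)
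\xrightarrow{\ \iota\ }H^k_c(A_g)\to\cdots.
\end{equation}
The preimage of $Y_{g+h}$ under block sum is $Y_g\times Y_h$, so $\iota$ is a
map of coalgebras. We have $A_1=[0,\infty)$ and $Y_1=(0,\infty)$, so $\cH_1$
is spanned by the odd class $\epsilon=\delta(1)$. Define
$\partial\colon\cH_g\to\cH_{g-1}$ by letting $\epsilon\otimes\partial x$ be
the component of $\Delta x$ in $\cH_1\otimes\cH_{g-1}$. Put $K=\ker\partial$.

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
By Proposition~\ref{prop:hopf}, $\partial$ is a graded derivation, so $K$ is a
subalgebra. Coassociativity gives $\Delta K\subset K\otimes\cH$, and then
cocommutativity gives $\Delta K\subset K\otimes K$. So $K$ is a connected
bialgebra, and hence a Hopf algebra. By \eqref{eq:comparison}, it suffices to
show that $\iota\colon K\to\bigoplus_gH^*_c(A_g)$ is bijective.

Block sum is a proper map of pairs
\[
(A_1\times A_{g-1},\ \{0\}\times A_{g-1})\longrightarrow(A_g,A_{g-1})
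\]
that is the identity on the subspace. On relative cohomology it sends
$x\in\cH_g$ to $\epsilon\otimes\iota\partial x$. The connecting map of the
first pair is $y\mapsto\epsilon\otimes y$. By naturality,
$\iota\partial\delta=\mathrm{id}$. In particular $\delta$ is injective, so
$\iota$ is surjective on $\cH$.

If $x\in K$ and $\iota x=0$, then $x=\delta y$ with $y=\iota\partial x=0$.
Thus $\iota|_K$ is injective. Next, $\partial^2=0$, because $\Delta$ is
graded-cocommutative and $\epsilon$ is odd. Given $x\in\cH$, put
$x'=x-\delta\iota\partial x$. Then $\partial x'\in K$ and
$\iota\partial x'=0$, so $\partial x'=0$. Since $\iota x'=\iota x$, the map
$\iota|_K$ is surjective.
\end{proof}

\section{Canonical forms with compact support}\label{sec:forms}

\subsection{Gaps and triangular coordinates}
For $0\ne M\subsetneq L$, put $\gap_M=\mu_{\min}(L/M)-\mu_{\max}(M)$. By
\eqref{eq:unique}, the sublattices with positive gap form a flag. If $L$ has
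rank $n$, a vector of length $\ell$ in $L/M$ has a lift of length at most
$\ell+ne^{\mu_{\max}(M)}$. This gives the second of the inequalities
\begin{equation}\label{eq:ext}
\begin{aligned}
\mu_{\min}(L)&\ge\min\{\mu_{\min}(M),\mu_{\min}(L/M)\},\\
\mu_{\max}(L)&\le\max\{\mu_{\max}(M),\mu_{\max}(L/M)\}+\log(n+1),
\end{aligned}
\end{equation}
and the first is clear. If $\mu_i<\mu_{i+1}$ and $M=L_{\le\mu_i}$, it also
gives $e^{\mu_{i+1}-\mu_i}\le e^{\gap_M}+n$. So an upper bound on all gaps
confines $L$ to a compact subset of $Y_n/\RR_{>0}$.

Identify $P_n$ with the group of upper triangular matrices $b$ with positive
diagonal, by $Q=b^Tb$. The corresponding lattice is $b\ZZ^n\subset\RR^n$. The
entries $\theta_{ij}$ of $db\,b^{-1}$, for $i\le j$, form a right-invariant
coframe. For diagonal matrices $t$, pullback along $(t,b)\mapsto e^tb$ is
given by
\begin{equation}\label{eq:flow}
\theta_{ij}\mapsto e^{t_i-t_j}\theta_{ij}\quad(i<j),\qquad
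\theta_{ii}\mapsto\theta_{ii}+dt_i.
\end{equation}
Call a form \emph{bounded} if it and each of its iterated covariant
derivatives are bounded for the $\GL_n(\RR)$-invariant metric. The Christoffel
symbols in our coframe are constant. So we may equally use the coefficients of
the form and their derivatives along the dual frame.

\subsection{Construction of the primitives}

\begin{proposition}\label{prop:cutoff}
For odd $g\ge3$, there is a bounded $\Gamma_g$-invariant form $\beta$ on
$P_g/\RR_{>0}$ such that $\wt\omega^{2g-1}=\omega^{2g-1}+d\beta$ has compact
support in $Y_g/\RR_{>0}$ and satisfies \eqref{eq:vanish}.
\end{proposition}

\begin{proof}
Write $\omega=\omega^{2g-1}$. For $0\ne M\subsetneq\ZZ^g$, the function
$\gap_M$ on $P_g/\RR_{>0}$ is Lipschitz, uniformly in $M$. Let $\lambda_M$ be
the convolution of the indicator function of $\{\gap_M\le2\}$ with a fixed
radial bump function of mass one and small radius. Then $\lambda_M=1$ where
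$\gap_M\le1$, and $\lambda_M=0$ where $\gap_M\ge3$. The derivatives of
$\lambda_M$ are bounded uniformly in $M$. Near any point, the $M$ with
$\lambda_M\not\equiv1$ form a flag.

For $0\le s<1$, define $\rho_s(L)$ as follows: for each $M$ in this flag,
multiply lengths in $M_\RR$ by $1-s+s\lambda_M(L)$, and leave $M_\RR^\perp$
unchanged. This gives a smooth map $\rho\colon[0,1)\times P_g\to P_g$ with
$\rho_0=\mathrm{id}$, commuting with $\Gamma_g$ and with scaling.

To compute $\rho^*\omega$ locally, we may assume that the flag is part of the
standard one. Put $\ell_k=1-s+s\lambda_{\ZZ^k}$. By \eqref{eq:flow},
\[
\rho^*\theta_{ij}=\ell_i\cdots\ell_{j-1}\,\theta_{ij}\quad(i<j),\qquad
\rho^*\theta_{ii}=\theta_{ii}+\sum_{i\le k<g}d\ell_k/\ell_k.
\]
The form $\omega$ has constant coefficients in the $\theta_{ij}$. By
\eqref{eq:vanish}, for each $k$, each of its monomials contains some
$\theta_{ij}$ with $i\le k<j$. Also $d\ell_k/\ell_k$ occurs at most once in
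any nonzero monomial. Hence $\rho^*\omega$ is a fixed polynomial in the
$\theta_{ij}$, $\ell_k$, and $d\ell_k$, and lies in the ideal
$(\ell_k,d\ell_k)$ for every $k$.

It follows that $\rho^*\omega$ extends to a closed bounded form on
$[0,1]\times P_g$. Let $\wt\omega$ be its restriction to $s=1$, and let
$\beta$ be its integral over $s$. Then $\wt\omega=\omega+d\beta$, and
$\wt\omega$ vanishes wherever some gap exceeds $3$. Finally, $\rho_s$
preserves $P_k\times P_{g-k}$ by \eqref{eq:sum} and \eqref{eq:unique}, so
$\wt\omega$ restricts to zero there.
\end{proof}

For a letter $\eta$ of genus $g$, let $\wt\eta$ be the form on $P_g$ obtained
by replacing its last factor with $\wt\omega^{2g-1}$. Put
$\tau=\frac1g\log\det b$, and fix $f\in C_c^\infty(\RR)$ with integral one.
For $s\in\RR$, we have a closed form $\alpha^s_\eta\in\cE_g$ given by
\begin{equation}\label{eq:alpha}
\alpha_\eta^s=f(\tau-s)\,d\tau\wedge\wt\eta,\qquad\text{with}\qquad
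\tfrac{d}{ds}\alpha^s_\eta=-d\bigl(f(\tau-s)\,\wt\eta\bigr).
\end{equation}
Its class $[\alpha_\eta]$ is independent of $s$. It vanishes on all proper
block sums, so it is primitive, and it lies in $K\otimes\RR$ because $g>1$.
The map of Theorem~\ref{thm:prim} is $\eta\mapsto\iota[\alpha_\eta]$. To prove
Theorems~\ref{thm:prim} and~\ref{thm:free}, it remains to show that the words
in the $[\alpha_\eta]$ are linearly independent in $\cH\otimes\RR$.

\section{Freeness of the algebra generated by the canonical forms}
\label{sec:free}

Given a word, we construct linear functionals $\Phi_R$ on $\cE_n$. As
$R\to\infty$ they kill exact forms of controlled size, and they single out the
given word among all words of the same or greater length.

Let $\fp_n$ be the space of traceless symmetric $n\times n$ matrices. Then
$Z_n=I_n^\vee$ is the space of $\mathrm O(n)$-coinvariants of
$\bigwedge\fp_n$. For a composition $\bn=(n_1,\ldots,n_r)$ of $n$, let
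$\Gamma_\bn\subset\Gamma_n$ be the block upper triangular subgroup. Put
$\fp_\bn=\bigoplus\fp_{n_i}\subset\fp_n$ and $Z_\bn=\bigotimes Z_{n_i}$, so
that $Z_\bn$ is a quotient of $\bigwedge\fp_\bn$.

\subsection{Averages over horospheres}
View each matrix $\xi$ as a right-invariant vector field on $\GL_n(\RR)$.
Write $|h|$ for the Euclidean norm of a matrix and $\|h\|=|h|+|h^{-1}|$. A
smooth function $F$ on $\GL_n(\RR)$, depending on a large parameter $R$, is
\emph{tame} if $F$ and each of its derivatives $\xi_1\cdots\xi_kF$ are bounded
by polynomials in $R+\log\|h\|$. Define tame forms on $P_n$ in the same way,
using covariant derivatives at $h^Th$.

Let $N$ be the group of real upper unitriangular matrices, and put
$a_R=\diag(e^{-R},e^{-2R},\ldots,e^{-nR})$. Using the invariant probability
measure, set
\[
E_R(F)=\int_{N/N(\ZZ)}F(a_Ru)\,du.
\]

\begin{lemma}\label{lem:horo}
If $F$ is tame and right $\Gamma_\bn$-invariant, and
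$\xi\in\bigoplus\mathfrak{sl}_{n_i}$, then $E_R(\xi F)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Derivatives of $F$ are again tame and invariant, so the $\xi$ for which the
conclusion holds for all $F$ form a Lie algebra. We may thus take $\xi$ in the
$\mathfrak{sl}_2$ at positions $i,i+1$ of one block. The corresponding $\SL_2$
normalizes $N'=\{u\in N:u_{i,i+1}=0\}$. Write $a_R=a'a$, where $a'$
centralizes this $\SL_2$ and $a=\diag(y^{-1},y)\in\SL_2(\RR)$, with
$y=e^{-R/2}$. Replace $F$ by $h\mapsto\int_{N'/N'(\ZZ)}F(a'hu')\,du'$. This is
a tame function on $\SL_2(\RR)/\SL_2(\ZZ)$, and we must show that
\[
\int_0^1(\xi F)(au_x)\,dx\to0,\qquad
u_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}.
\]

First we cut off the cusp. Let $X=y^{-c}$, for a small $c>0$ chosen below.
Where $\mu_1(h\ZZ^2)<0$, the shortest vector is unique up to sign, so $\mu_1$
is smooth with bounded derivatives. Hence there is a tame function $\kappa$ of
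$\mu_1$ equal to $0$ for $e^{\mu_1}\le1/X$ and to $1$ for $e^{\mu_1}\ge2/X$.
If $au_x\ZZ^2$ has a nonzero vector of length at most $2/X$, then
$|p+qx|\le2y/X$ for some integers $p$ and $1\le q\le2/(yX)$. Such $x\in[0,1]$
have measure $O(X^{-2})$, which is exponentially small in $R$. So we may
replace $\xi F$ by $\varphi=\xi(\kappa F)$. This function has compact support
and integral zero on $\SL_2(\RR)/\SL_2(\ZZ)$.

Now we unfold. Each lattice in the support of $\varphi$ has a reduced basis
$h$, with $|h|\le2X$. Let $\chi\ge0$ be a fixed smooth function of $|h|/X$,
equal to $1$ for $|h|\le2X$ and to $0$ for $|h|\ge3X$. With $\gamma$ running
over $\SL_2(\ZZ)$, put
\[
\varphi_0(h)=\frac{\varphi(h)\chi(h)}{\sum_\gamma\chi(h\gamma)},\qquad
\Psi(v)=\int_\RR\varphi_0(u_xh)\,dx,
\]
where in the second formula $h$ is any matrix in $\SL_2(\RR)$ with bottom row
$v$. The function $\Psi$ on $\RR^2$ has integral zero and is supported in
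$1/(3X)\le|v|\le3X$. Every power of $R$ is $O(X)$, so the $C^1$ norms of
$\varphi_0$ and $\Psi$ are $O(X^C)$, with an absolute exponent $C$. Since
$\varphi(h)=\sum_\gamma\varphi_0(h\gamma)$ and $au_x=u_{x/y^2}a$, we get
\[
\int_0^1\varphi(au_x)\,dx=y^2\sum_{v\in\ZZ^2\text{ primitive}}\Psi(yv).
\]
By M\"obius inversion, the absolute value of this is at most
\[
\sum_{1\le m\le3X/y}\frac1{m^2}\,\Bigl|(my)^2\sum_{v\in\ZZ^2}\Psi(myv)\Bigr|.
\]
Between the bars is a Riemann sum of mesh $my$ for $\int\Psi=0$, which is
$O(myX^{C+2})$. The total is $O(yX^{C+2}\log(X/y))$. This tends to zero if
$c<1/(C+2)$.
\end{proof}

For a form $\phi$ on $P_n$ and $z\in\bigwedge\fp_n$ of the same degree, let
$\phi[z]$ be the function on $\GL_n(\RR)$ obtained by pulling $\phi$ back
along $h\mapsto h^Th$ and evaluating on $z$. It is tame if $\phi$ is.

\begin{corollary}\label{cor:horo}
Let $\phi$ be a tame $\Gamma_\bn$-invariant form, and let
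$z\in\bigwedge\fp_\bn$. Then
\begin{enumerate}
\item $E_R((d\phi)[z])\to0$;
\item $E_R(\phi[z])\to0$ if $z$ maps to zero in $Z_\bn$.
\end{enumerate}
\end{corollary}

\begin{proof}
The fields in $[\fp_n,\fp_n]\subset\mathfrak{so}_n$ are tangent to the fibers
of $h\mapsto h^Th$. So Cartan's formula writes $(d\phi)[z]$ as a sum of terms
$\xi(\phi[z'])$ with $\xi\in\fp_\bn$, and the lemma gives (1).

In (2), $z$ is a sum of terms $\xi\cdot z'$, with
$\xi\in\bigoplus\mathfrak{so}_{n_i}$, and terms $o\cdot z'-z'$, with $o$ a
diagonal matrix of signs. For the first kind,
$\phi[\xi\cdot z']=-\xi(\phi[z'])$ and the lemma applies. The second kind has
average zero, because $\phi[o\cdot z'](a_Ru)=\phi[z'](a_R\,ouo)$.
\end{proof}

\subsection{Tensors with vanishing products}\label{sec:cycles}
Let $I$ be the exterior Hopf algebra on primitive generators $\omega^{2g-1}$,
for odd $g\ge3$. By Section~\ref{sec:invariant}, each $I_n$ is a quotient Hopf
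algebra of $I$. So $\RR=Z_1\subset Z_2\subset\cdots$ are subalgebras of
$I^\vee$, and the map $Z_m\otimes Z_n\to Z_{m+n}$ induced by block sum is
multiplication in $I^\vee$. Its image lies in
$Z_{\max(m,n)}\subset Z_{m+n-1}$. In other words, the nonunital algebra
\[
Z=\bigoplus_{n\ge1}Z_n\sigma^n\subset I^\vee[\sigma]
\qquad\text{satisfies}\qquad Z\cdot Z\subset\sigma Z.
\]
Identify $Z^{\otimes r}$ with the sum of the $Z_\bn$ over compositions with
$r$ parts. Let $m_i\colon Z^{\otimes r}\to Z^{\otimes(r-1)}$ multiply the
factors in positions $i$ and $i+1$.

\begin{lemma}\label{lem:cycle}
Given $v_1,\ldots,v_r\in Z$, there is $z\in Z^{\otimes r}$ such that $m_iz=0$
for all $i$, and $z-v_1\otimes\cdots\otimes v_r$ is a combination of tensors
having $\sigma$ as one of their factors.
\end{lemma}

\begin{proof}
For $v\in Z$, define
\[
D_v(z_1\otimes z_2\otimes\cdots)=
(v\otimes z_1-\sigma\otimes\sigma^{-1}vz_1)\otimes z_2\otimes\cdots.
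\]
Then $m_1D_v=0$ and $m_{i+1}D_v=D_vm_i$. Take
$z=D_{v_1}\cdots D_{v_{r-1}}v_r$.
\end{proof}

\noindent This construction preserves both the total degree and the total
power of $\sigma$.

\subsection{Integration over cones}
Let $C_\bn$ be the cone of diagonal matrices $t$ with $t_1\le\cdots\le t_n$
that are constant on the blocks of $\bn$. Orient it by using the values on the
blocks, in order, as coordinates. For $t\in C_\bn$ and upper triangular $b$,
conjugation by $e^t$ does not enlarge any entry of $b$ or $b^{-1}$. Since
$e^tb=(e^tbe^{-t})e^t$, it follows that
\begin{equation}\label{eq:distort}
\|b\|^{-1}|e^tv|\le|e^tbv|\le\|b\|\,|e^tv|\quad(v\in\RR^n),
\qquad |\mu_i(e^tb\ZZ^n)-t_i|\le\log\|b\|.
\end{equation}

For $\phi\in\cE_n$, define a form $J_\bn\phi$ on $P_n$ by pulling back along
$(t,b)\mapsto e^tb$ and integrating over $t\in C_\bn$. By \eqref{eq:distort},
the integrand has compact support in $t$, locally uniformly in $b$. The map
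$b\mapsto e^tb$ rescales the successive orthogonal complements in the standard
flag of type $\bn$. It therefore commutes with $\Gamma_\bn$, and $J_\bn\phi$
is $\Gamma_\bn$-invariant.

Suppose that $z\in Z^{\otimes r}$ is killed by every $m_i$. For each
composition $\bn$ of $n$ with $r$ parts, lift its component in $Z_\bn$ to
$z_\bn\in\bigwedge\fp_\bn$. Put
\[
\Phi_R(\phi)=\sum_\bn E_R\bigl((J_\bn\phi)[z_\bn]\bigr).
\]

\begin{lemma}\label{lem:stokes}
If $\psi_R\in\cE_n$ is tame and supported where all $|\mu_i|=O(R^2)$, then
$\Phi_R(d\psi_R)\to0$.
\end{lemma}

\begin{proof}
For any composition $\bfm$, the integral defining $J_\bfm\psi_R$ at $b$ runs
over $|t|=O(R^2+\log\|b\|)$, by \eqref{eq:distort}. Pullback by $e^t$
multiplies coefficients, and their derivatives along the frame, by products of
the factors $e^{t_i-t_j}\le1$ in \eqref{eq:flow}. So $J_\bfm\psi_R$ is tame.

Let $\bn(i)$ be obtained from $\bn$ by merging parts $i$ and $i+1$. The facets
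of $C_\bn$ are the $C_{\bn(i)}$, and Stokes' theorem gives
\[
J_\bn d\psi_R=(-1)^rdJ_\bn\psi_R+\sum_{i=1}^{r-1}(-1)^{i-1}J_{\bn(i)}\psi_R.
\]
The first term contributes $o(1)$ by Corollary~\ref{cor:horo}(1). Group the
others by $i$ and $\bfm=\bn(i)$. The image of $\sum_{\bn(i)=\bfm}z_\bn$ in
$Z_\bfm$ is a component of $m_iz=0$. So each group contributes $o(1)$ by
Corollary~\ref{cor:horo}(2).
\end{proof}

\subsection{Proof of Theorems~\ref{thm:prim} and~\ref{thm:free}}
Let $w=(\eta_1,\ldots,\eta_k)$ be a word whose letters have genera
$\bg=(g_1,\ldots,g_k)$, with sum $n$. For every $S$, the product
$[\alpha_{\eta_1}]*\cdots*[\alpha_{\eta_k}]$ is represented by
\[
\phi_w^S=\alpha_{\eta_1}^{S}*\alpha_{\eta_2}^{2S}*\cdots*\alpha_{\eta_k}^{kS}.
\]
This is a sum over flags $0=M_0\subset\cdots\subset M_k=L$ of type $\bg$. On
the support of a summand, all $\mu_i(M_j/M_{j-1})$ are $jS+O(1)$. By
\eqref{eq:ext}, for $S\ge0$ we get $\mu_{\max}(M_j)\le jS+O(1)$ and
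$\mu_{\min}(L/M_{j-1})\ge jS-O(1)$. So for $S$ at least some $S_0$,
\begin{equation}\label{eq:support}
M_j=L_{\le(j+1/2)S},\qquad
\mu_i(L)=jS+O(1)\quad\text{for $i$ in the $j$th block of $\bg$}.
\end{equation}
In particular, at most one flag contributes at each point. For the standard
flag, the map $\pi\colon P_n\to\prod P_{g_j}$ to the subquotients takes the
diagonal blocks of $b$, and pulls the coframes back to part of the coframe.
Every flag is a $\Gamma_n$-translate of a standard one. Hence $\phi^S_w$ is
bounded, uniformly in $S\ge S_0$. By \eqref{eq:alpha} and the Leibniz rule,
$\frac d{dS}\phi^S_w=d\psi^S_w$, where $\psi^S_w$ is a combination of products
of the same shape. It too is uniformly bounded and supported as in
\eqref{eq:support}.

Suppose that $\sum c_w[\phi_w^S]=0$ is a homogeneous relation in genus $n>0$,
with all $c_w\ne0$. Write $\sum c_w\phi_w^{S_0}=d\psi$, with $\psi\in\cE_n$.
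Then
\[
\sum c_w\phi_w^{R^2}=d\psi_R,\qquad
\psi_R=\psi+\int_{S_0}^{R^2}\sum c_w\psi^S_w\,dS,
\]
and $\psi_R$ satisfies the hypotheses of Lemma~\ref{lem:stokes}.

Choose a word $w_0$ of minimal length $r$ in the relation. If its $j$th letter
has genus $g$, let $v_j\in Z_g\sigma^g$ be dual to that letter in the monomial
basis of $I_g$. Define $\Phi_R$ using the tensor $z$ of Lemma~\ref{lem:cycle}.
We claim that, for $w$ in the relation,
\begin{equation}\label{eq:claim}
\lim_{R\to\infty}\Phi_R(\phi_w^{R^2})=
\begin{cases}\pm1&\text{if }w=w_0,\\0&\text{otherwise.}\end{cases}
\end{equation}
With Lemma~\ref{lem:stokes} this gives $c_{w_0}=0$, a contradiction.

To prove the claim, let $b=a_Ru$, with $u$ in a fixed bounded fundamental
domain for $N(\ZZ)$. Then $\log\|b\|=O(R)$. Suppose that $\bn$ has $r$ parts,
$t\in C_\bn$, and $e^tb$ lies in the support of $\phi_w^{R^2}$. By
\eqref{eq:distort} and \eqref{eq:support}, $t_i=jR^2+O(R)$ on the $j$th block
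of $\bg$. But $t$ has at most $r\le k$ distinct entries. For large $R$ this
forces $\bn=\bg$. The same two formulas show that the first $g_1+\cdots+g_j$
basis vectors lie in $M_j$, so only the standard flag contributes.

Thus $\Phi_R(\phi_w^{R^2})=0$ if $k>r$. Let $k=r$, and write $s_j$ for the
value of $t\in C_\bg$ on the $j$th block. At these points $b$, the integrand
of $J_\bg\phi_w^{R^2}$ is
\[
\bigwedge_{j=1}^r f(\tau_j+s_j-jR^2)\,(d\tau_j+ds_j)\wedge\pi_j^*\wt\eta_j,
\qquad\tau_j=\pi_j^*\tau=O(R).
\]
Its support in $(s_1,\ldots,s_r)\in\RR^r$ lies inside the cone, so its
integral is $\pm\bigwedge_j\pi_j^*\wt\eta_j$. By
Proposition~\ref{prop:cutoff}, this differs from $\pm\bigwedge_j\pi_j^*\eta_j$
by the differential of a bounded $\Gamma_\bg$-invariant form. By
Corollary~\ref{cor:horo}(1), the difference contributes $o(1)$.

On the block upper triangular group, $\pi$ is induced by a homomorphism, and
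the fields in $\fp_\bg$ are tangent to this group. So there
$(\bigwedge_j\pi_j^*\eta_j)[z_\bg]$ is the constant
$\langle\eta_1\otimes\cdots\otimes\eta_r,z_\bg\rangle$. Tensors with a factor
$\sigma$ have no component in $Z_\bg$, because every $g_j>1$. The constant is
therefore $1$ if $w=w_0$ and $0$ otherwise. This proves \eqref{eq:claim}.\qed

\section{Further consequences}

\subsection{Proof of Corollary~\ref{cor:growth}}
By Theorem~\ref{thm:free}, $\dim W_0H_c^{2g+k}(\cA_g)$ is at least the number
of words of bidegree $(g,g+k)$. Call $k$ the \emph{excess} of such a word. The
letters $\omega^{2g-1}$ have excess zero. Words in them are counted by genus
by the series $(1-x^2)/(1-x^2-x^3)$, whose coefficients are asymptotic to a
positive multiple of $\varrho^g$. Appending one fixed word of excess $k$ gives
the required bound for that $k$. The letter $\omega^{4i+1}\wedge\omega^{4i+5}$
has excess $4i+1$, and the sums of the numbers $5,9,13,\ldots$ miss exactly
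the ten listed values.

Since $\delta$ is injective, \eqref{eq:les} gives
\[
\dim H_c^{2n+k}(Y_n)=\dim W_0H_c^{2n+k}(\cA_n)
+\dim W_0H_c^{2(n-1)+k+1}(\cA_{n-1}).
\]
So the bound holds for the left side whenever $k$ or $k+1$ is the excess of a
word. By transfer, $H_c^{2n+k}(Y_n)$ is a summand of
$H_c^{2n+k}(P_n/\SL_n(\ZZ))$, which is Poincar\'e dual to
$H^{\binom n2-n-k}(\SL_n(\ZZ))$.\qed

\subsection{Comparison with the sharbly coproduct}
The following observation was not used above. A sharbly $[v_1,\ldots,v_m]$ of
nonzero integral linear forms corresponds to the locally finite chain
$x\mapsto\sum x_iv_i^2$, for $x\in\RR^m_{>0}$ \cite[\S4]{AMP}. Integrate
$\alpha*\beta^S$ over it, where $\beta^S$ is $\beta$ moved to lattices $e^S$
times as long. For a contributing $M$, put $V=\{i:v_i|_M=0\}$. Then $x_i=O(1)$
for $i\notin V$, so $\mu_{\max}$ is bounded above on
$\bigcap_{i\in V}\ker v_i$. For large $S$ this sublattice must therefore equal
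$M$. The form on $M$ is $\sum_{i\notin V}x_iv_i^2$. The form on $L/M$ is
$\sum_{i\in V}x_iv_i^2$, plus a bounded term depending smoothly on the other
variables. After rescaling the $x_i$ with $i\in V$ by $e^{2S}$, we see that
the integral tends to
\[
\sum_V\pm\int_{[v_i|_M\,:\,i\notin V]}\alpha\ \cdot\int_{[v_i\,:\,i\in V]}\beta
\]
as $S\to\infty$, with shuffle signs. So, up to the order of the factors, $*$
is dual to the coproduct of \cite{AMP}, which is that of \cite{BCGP} by
\cite{PP}.

\begin{thebibliography}{BBCMMW}

\bibitem[AMP]{AMP} A.~Ash, J.~Miller, and P.~Patzt, \emph{Hopf algebras,
Steinberg modules, and the unstable cohomology of $\SL_n(\ZZ)$ and
$\GL_n(\ZZ)$}, arXiv:2404.13776.

\bibitem[Bor]{Bor} A.~Borel, \emph{Sur la cohomologie des espaces fibr\'es
principaux et des espaces homog\`enes de groupes de Lie compacts}, Ann. of
Math. \textbf{57} (1953).

\bibitem[BS]{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic
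groups}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem[BBCMMW]{BBCMMW} M.~Brandt, J.~Bruce, M.~Chan, M.~Melo, G.~Moreland,
and C.~Wolfe, \emph{On the top-weight rational cohomology of $\cA_g$}, Geom.
Topol. \textbf{28} (2024).

\bibitem[Bro12]{Bro12} F.~Brown, \emph{Mixed Tate motives over $\ZZ$}, Ann. of
Math. \textbf{175} (2012).

\bibitem[Bro23]{Bro23} F.~Brown, \emph{Bordifications of the moduli spaces of
tropical curves and abelian varieties, and unstable cohomology of $\GL_g(\ZZ)$
and $\SL_g(\ZZ)$}, arXiv:2309.12753.

\bibitem[BCGP]{BCGP} F.~Brown, M.~Chan, S.~Galatius, and S.~Payne, \emph{Hopf
algebras in the cohomology of $\cA_g$, $\GL_n(\ZZ)$, and $\SL_n(\ZZ)$},
arXiv:2405.11528.

\bibitem[BPP]{BPP} F.~Brown, E.~Panzer, and J.-L.~Portner, \emph{The motivic
Lie algebra embeds into the cohomology of the general linear group},
arXiv:2607.29671.

\bibitem[Cas]{Cas} J.~W.~S.~Cassels, \emph{An introduction to the geometry of
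numbers}, Springer, 1959.

\bibitem[Fra]{Fra} J.~Franke, \emph{A topological model for some summand of
the Eisenstein cohomology of congruence subgroups}, in Eisenstein series and
applications, Progr. Math. 258, Birkh\"auser, 2008.

\bibitem[Gra]{Gra} D.~Grayson, \emph{Reduction theory using semistability},
Comment. Math. Helv. \textbf{59} (1984).

\bibitem[GHV]{GHV} W.~Greub, S.~Halperin, and R.~Vanstone, \emph{Connections,
curvature, and cohomology}, vol.~III, Academic Press, 1976.

\bibitem[GHT]{GHT} S.~Grushevsky, K.~Hulek, and O.~Tommasi, \emph{Stable Betti
numbers of (partial) toroidal compactifications of the moduli space of abelian
varieties}, arXiv:1702.06218.

\bibitem[KSV]{KSV} M.~Kapranov, O.~Schiffmann, and E.~Vasserot, \emph{The
spherical Hall algebra of $\mathrm{Spec}(\ZZ)$}, arXiv:1202.4073.

\bibitem[KPT]{KPT} M.~Kontsevich, V.~Pestun, and Y.~Tschinkel,
\emph{Equivariant birational geometry and modular symbols}, arXiv:1902.09894.

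\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Cohomological Hall
algebra, exponential Hodge structures and motivic Donaldson--Thomas
invariants}, Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem[KRS]{KRS} A.~Kupers, D.~Rudenko, and I.~Sierra, \emph{Mixed Tate
motives over number fields}, arXiv:2608.26392.

\bibitem[PP]{PP} U.~Pal and S.~Payne, \emph{The Quillen and sharbly Hopf
algebra structures on Steinberg homology coincide}, arXiv:2609.38735.

\bibitem[PW]{PW} P.~Patzt and T.~Willwacher, \emph{The graph complex and the
homology of the general linear groups revisited}, arXiv:2610.12263.

\bibitem[Sar]{Sar} P.~Sarnak, \emph{Asymptotic behavior of periodic orbits of
the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. \textbf{34}
(1981).

\bibitem[Wil15]{Wil15} T.~Willwacher, \emph{M.~Kontsevich's graph complex and
the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200}
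(2015).

\bibitem[Wil26]{Wil26} T.~Willwacher, \emph{On free generators in the
Grothendieck--Teichm\"uller Lie algebra}, arXiv:2607.18793.

\bibitem[Zag]{Zag} D.~Zagier, \emph{Eisenstein series and the Riemann zeta
function}, in Automorphic forms, representation theory and arithmetic (Bombay,
1979), Springer, 1981.

\end{thebibliography}
\end{document}
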